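\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}

\begin{document}

\title[Non-local minimal surfaces in dimension five]{Non-local minimal surfaces of small order are smooth up to dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{\bf Introduction}

This paper concerns the singular set of non-local minimal surfaces, the boundaries of sets that minimize the $H^{s/2}$ seminorm of their characteristic function, $0<s<1$. Caffarelli, Roquejoffre and Savin \cite{CRS} introduced these surfaces and reduced their regularity to the classification of minimizing cones. They left open the optimal dimension, which for the area functional was found by means of Simons' identity \cite{Si}.

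For general $s$, minimizing cones are flat in $\R^2$ by Savin and Valdinoci \cite{SV}, and in $\R^3$ by a recent theorem of Thompson \cite{Th}. In $\R^8$ the Simons cone is a minimizer \cite{PW}. For $s$ close to $1$ one can compare with the classical theory, and flatness holds up to dimension seven, both for minimizing cones \cite{CV} and for stable ones \cite{CCS1, CDSV, DSTV}.

For small $s$ there is no such comparison, and the answer is different. D\'avila, del Pino and Wei \cite{DPW} found stable singular cones in $\R^7$, and Palatucci \cite{Pa} showed that one of them is a minimizer. Tsiamis \cite{Ts} proved flatness in $\R^3$ in this regime and raised the question of dimensions $4$, $5$ and $6$.

We settle dimensions $4$ and $5$. For small $s$, non-local minimal surfaces in $\R^n$ are smooth when $n\le5$, and in general their singular set has dimension at most $n-6$. The first singular cone therefore appears in dimension $6$ or $7$. We do not decide the case $n=6$, and we obtain nothing new when $s$ is not small.

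We start from the stability inequality on the sphere and the test functions $1-a\cdot\nu$, where $\nu$ is the normal. Both come from \cite{Ts} and are used in \cite{Th}. They give an upper bound for a non-local Dirichlet energy of $\nu$, and the difficulty is to bound this energy from below with a good enough constant. The proof has four steps.

a) The two phases have almost the same volume, as in \cite{Ts}, and the matrix $M=\int x\otimes\nu$ lies in an explicit region.

b) If $\int\nu$ is large, then the cone is monotone in one direction, hence flat.

c) The long range part of the energy is estimated by a positive definite cubic polynomial, in the manner of the linear programming bounds for points on spheres \cite{DGS, CK}.

d) The short range part, which no polynomial detects, is estimated in terms of $M$ through an exact two-point identity.

Step d) is the main new ingredient, and it does not use the equation. The final comparison is numerical and its margin is small, so we give the intermediate constants. They are rounded in the safe direction and can be checked by hand.

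\section{\bf Definitions, notations and main result}

For a bounded open set $\Omega\subset\R^n$ let
$$\mathcal J_\Omega(E)=\iint_{(E\times E^c)\setminus(\Omega^c\times\Omega^c)}\frac{dx\,dy}{|x-y|^{n+s}}.$$
A minimizer in $\Omega$ has least $\mathcal J_\Omega$ among the sets which agree with it outside $\Omega$. A point of $\p E$ is singular if $\p E$ is not a $C^\infty$ hypersurface near it.

\begin{defn}
Let $E$ be a cone such that $\Sigma=\p E\setminus\{0\}$ is smooth and not empty, with inner normal $\nu$. We say that $E$ is \emph{stable} if
$$\mathrm{p.v.}\int\frac{\chi_E(y)-\chi_{E^c}(y)}{|x-y|^{n+s}}\,dy=0\quad\mbox{for }x\in\Sigma,$$
and if for every Lipschitz $\zeta$ with compact support in $\Sigma$
\begin{equation}\label{stab}
\iint_{\Sigma\times\Sigma}\frac{\frac12(\zeta(x)-\zeta(y))^2-(1-\nu(x)\cdot\nu(y))\zeta(x)^2}{|x-y|^{n+s}}\ge0.
\end{equation}
\end{defn}

The form in (\ref{stab}) is the second variation of $\mathcal J$, see \cite{DPW} and \cite[Theorem 6.1]{F}. Thus minimizing cones which are smooth away from $0$ are stable. By translation invariance the normal solves the Jacobi equation (see \cite{DPW, Ts})
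\begin{equation}\label{jac}
\mathrm{p.v.}\int_\Sigma\frac{\nu(y)-(\nu(x)\cdot\nu(y))\,\nu(x)}{|x-y|^{n+s}}\,d\mathcal H^{n-1}(y)=0.
\end{equation}

\begin{thm}\label{main}{\bf Main theorem}

There exists $s_0>0$ such that the following holds for $0<s<s_0$.

a) Every stable cone in $\R^n$, $3\le n\le5$, is a half-space.

b) Let $E$ be a minimizer in $\Omega\subset\R^n$. If $n\le5$ then $\p E\cap\Omega$ is smooth. If $n\ge6$ its singular set has Hausdorff dimension at most $n-6$.
\end{thm}

\begin{cor}\label{cor}
Let $0<s<s_0$ and $3\le n\le5$.

a) If the subgraph of $v:\R^n\to\R$ is a minimizer in every ball of $\R^{n+1}$, then $v$ is affine.

b) Every stable solution $v:\R^n\to(-1,1)$ of $(-\triangle)^{s/2}v=v-v^3$ depends on only one variable.
\end{cor}

{\it Notation.} Until the last section we fix a stable cone in $\R^n$, $3\le n\le5$, and denote by $E$ its product with $\R^{5-n}$. Let $\Gamma$ be the regular part of $\p E\cap S^4$, and let $dy$ be the uniform \emph{probability} measure on $S^4$. On the sphere we set
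$$u=\chi_E-\chi_{E^c},\qquad \nabla u\,dy=\nu\,d\mu,\qquad P=\mu(S^4)>0,\qquad \bar u=\int u\,dy.$$
Thus $\mu$ is a fixed multiple of the surface measure of $\Gamma$. From now on double integrals are taken with respect to $d\mu(x)\,d\mu(y)$. A function on $\Gamma$ is evaluated at $y$ when it carries a prime, and at $x$ otherwise. We write
$$t=x\cdot y=\cos\theta,\qquad w=\nu\cdot\nu',\qquad p=x\cdot\nu',\qquad q=y\cdot\nu.$$

We denote by $\lambda_l$ the component of a function or measure $\lambda$ in the spherical harmonics of degree $l$, and we put $a_l=\|u_l\|^2$, so that $\sum a_l=1$. Recall that $\|\lambda_l\|^2=\iint Z_l(t)\,d\lambda\,d\lambda$, where
$$Z_0=1,\quad Z_1=5t,\quad Z_2=\tfrac12(35t^2-7),\quad Z_3=\tfrac12(105t^3-45t).$$
Constants $C$ are absolute unless we say otherwise, and $s$ is always smaller than an absolute constant.

\section{\bf Integral identities}

Fix $x\in\Gamma$ and a vector $\xi\perp x$. For smooth $F=F(t)$ the divergence theorem on $S^4$ gives
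\begin{align}
\int F\,\xi\cdot\nu'\,d\mu(y)&=\int u\,(\xi\cdot y)\,(4F+tF')\,dy,\label{i1}\\
\int Fp\,d\mu(y)&=-\int u\,\frac{((1-t^2)^2F)'}{1-t^2}\,dy,\label{i2}\\
\int Fpq\,d\mu(y)&=\int u\,q\,(5tF-(1-t^2)F')\,dy,\label{i3}\\
\int F\,\big((\xi\cdot y)w-q\,\xi\cdot\nu'\big)\,d\mu(y)&=0.\label{i4}
\end{align}
The first three come from the tangential parts of the fields $F\xi$, $Fx$, $Fqx$. The last one holds because $(\xi\cdot y)\nu-(\nu\cdot y)\xi$ generates rotations which fix $x$.

We shall use (\ref{i1}) for kernels which blow up at most like $(1-t)^{-5/4}$, and the other identities for kernels which blow up at most like $(1-t)^{-2}$. Such integrals are understood as limits, after cutting off $F$ smoothly at $1-t\sim\eps$. The terms containing the derivative of the cutoff are uniformly bounded and tend to $0$. In (\ref{i2}) this is because the averages of $u$ on small spheres around $x$ tend to $0$. In particular we may integrate in $x$ before passing to the limit.

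Under $dy$, the variable $t$ has density $\frac34(1-t^2)$ and the pair $(t,q)$ has density $\frac3{2\pi}\sqrt{1-t^2-q^2}$. For a kernel $g(t)$ we define
$$T_g(x)=\int u\,q\,g(t)\,dy,\qquad [g]=\int|q\,g|\,dy=\frac1\pi\int_0^\pi|g|\sin^4\theta\,d\theta.$$
Since $|u|=1$ we have $T_g\le[g]$. By (\ref{i1}), for $F\ge0$,
\begin{equation}\label{bath}
\int F\,d\mu(y)\le[4F+tF']+\int F\,(1-w)\,d\mu(y).
\end{equation}
An estimate of this type appears in \cite{Th}. The average of $T_g$ depends only on the numbers $a_l$.

\begin{lem}\label{spec}
Let $g=\frac{c}{(1-t)^2}+\frac{\tilde c}{1-t}+c_0+c_1t+c_2t^2+c_3t^3$. Then
$$\int T_g\,d\mu=\sum_{l\ge1}G_l\,a_l,\qquad G_l=3c+\frac{6(\tilde c-c)}{(l+1)(l+2)}+\gamma_l,$$
where $\gamma_l=0$ for $l\ge5$ and
$$\gamma_1=\tfrac45c_0+\tfrac4{35}c_2,\quad\gamma_2=\tfrac27c_1+\tfrac2{21}c_3,\quad\gamma_3=\tfrac4{35}c_2,\quad\gamma_4=\tfrac8{165}c_3.$$
\end{lem}

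\begin{proof}
Let $P_l=Z_l/Z_l(1)$. If $g=F'$ is smooth then $T_g=\nu\cdot\nabla(F*u)$, so the formula holds with
$$G_l=l(l+3)\int FP_l\,dy=\frac34\int_{-1}^1(1-t^2)^2g\,P_l'\,dt.$$
When our $g$ is truncated, $(1-t^2)^2g$ stays bounded in $BV$. Hence $G_l$ is bounded uniformly in $l$ and $\eps$, and we can pass to the limit.

Since $\frac12(l+1)(l+2)P_l$ is the derivative of the Legendre polynomial of degree $l+1$, we have $\int(1-t)^{-1}P_l\,dy=3/((l+1)(l+2))$. Together with $\triangle_{S^4}\log(1-t)=\frac2{1-t}-3$, this gives the contribution of the two singular terms. The polynomial terms are computed directly.
\end{proof}

We will work with the polynomial $\Pi=t^2(3t+2)^2/25$ and the nonnegative kernels
\begin{align*}
r_1&=\frac\Pi{1-t}=\frac1{1-t}-(1+t+0.84t^2+0.36t^3),\\
r_2&=\frac\Pi{(1-t)^2}=\frac1{(1-t)^2}-\frac{3.2}{1-t}+2.2+1.2t+0.36t^2.
\end{align*}
The averages of $t^2$, $t^4$, $t^6$ in $\theta$ are $\frac12$, $\frac38$, $\frac5{16}$, which gives $[r_1]=0.0725$ and $[r_2]=0.7475$. All the $G_l$ are positive for $g=r_1$, and Lemma \ref{spec} yields
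\begin{equation}\label{crof}
0.104\,a_1+0.18\,a_2+0.204\,a_3\le0.0725\,P.
\end{equation}

\section{\bf The stability inequality on the sphere}

With $D=1-2\rho t+\rho^2$, we define
$$k_s(t)=2\int_0^1\frac{\rho^3+\rho^s}{D^{(5+s)/2}}\,d\rho,\qquad h_s(t)=2\int_0^1\frac{(\rho^{s/2}-\rho^{3/2})^2}{D^{(5+s)/2}}\,d\rho,$$
$$Q(\varphi,\psi)=\iint k_s\Big(\tfrac12(\varphi-\varphi')(\psi-\psi')-(1-w)\varphi\psi\Big).$$
We call $\varphi$ admissible if it is bounded, locally Lipschitz on $\Gamma$, and $\iint k_s(\varphi-\varphi')^2<\infty$. For smooth links the next lemma is in \cite{Ts}. We include the proof because our link may have singularities when $n<5$.

\begin{lem}\label{link}
The components $\nu_i$ are admissible, and for every admissible $\varphi$
$$Q(\nu_i,\varphi)=0,\qquad Q(\varphi,\varphi)+\iint h_s\varphi\varphi'\ge0.$$
\end{lem}

\begin{proof}
In this proof constants may depend on $E$ and $s$. Integrating $|x-y|^{-5-s}$ over $\R^{5-n}$ gives a multiple of the kernel of $\R^n$, so (\ref{jac}) holds for the product cone. So does (\ref{stab}), as one sees by testing in $\R^n$ with the $L^2$ norm of $\zeta$ in the extra variables and using the triangle inequality.

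Suppose first that $\varphi$ has compact support in $\Gamma$. Since $k_s=2\int_0^\infty\rho^3D^{-(5+s)/2}d\rho$, the equality follows by integrating (\ref{jac}) along rays. For the inequality take
$$\zeta(\rho x)=\rho^{-\frac{3-s}2}\chi(R^{-1}\log\rho)\,\varphi(x),\qquad \chi\in C_c^\infty(\R),\quad\int\chi^2=1.$$
In polar coordinates, the left side of (\ref{stab}) divided by $R$ is a positive multiple of
$$Q(\varphi,\varphi)+\iint h_s\varphi\varphi'+\iint\varphi\varphi'\int_0^\infty\frac{\rho^{(3+s)/2}\,\|\chi-\chi(\cdot+R^{-1}\log\rho)\|_{L^2}^2}{D^{(5+s)/2}}\,d\rho.$$
The inner integral is at most $CR^{-2}|x-y|^{-2-s}$, which is integrable because $\mu(B_\rho)\le C\rho^3$. We let $R\to\infty$.

If $n<5$, let $d$ be the distance to $\{0\}\times\R^{5-n}$. Then $\mu(\{d<\eps\})\le C\eps^2$, and by homogeneity $\int k_s(1-w)\,d\mu(y)\le Cd^{-1-s}$. Hence $\iint k_s(1-w)<\infty$ and $\nu_i$ is admissible. The cutoffs $\eta=\min\{1,(d/\eps-1)_+\}$ satisfy $\iint k_s(\eta-\eta')^2\le C\eps^{1-s}$. So we may apply the result to $\eta\varphi$ and let $\eps\to0$.
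\end{proof}

\begin{lem}\label{ker}
Let $\omega=(1-t)^{-5/4}$ and
$$k=\frac{2(2-t)}{3(1-t)^2},\qquad h=\frac3{4(1-t)}-0.034-0.021\,t.$$
Then
$$k_s\ge(1-Cs)k,\qquad |k_s-k|\le Cs(1-t)^{-17/8},\qquad h_s\le h+Cs\,\omega.$$
\end{lem}

\begin{proof}
Let $s=0$ first. The substitution $v=\sinh(\frac12\log\rho)$ gives
$$k_0=\int_\R(1+4v^2)K\,dv=k,\qquad k_0-h_0=\int_\R\frac{K\,dv}{\sqrt{1+v^2}},\qquad K=\frac18\Big(v^2+\frac{1-t}2\Big)^{-5/2}.$$
Write $(1+v^2)^{-1/2}=1-v^2/2+\psi(v)$, where $\psi\ge0$. We obtain
$$h_0=\frac3{4(1-t)}-\int_\R\psi K\,dv,$$
and the last integral is convex in $t$. At $t=0$ its value and its derivative are
$$\mathrm B(\tfrac54,\tfrac54)-\tfrac7{12}=0.0346\ldots,\qquad 5\,\mathrm B(\tfrac74,\tfrac74)-\tfrac54=0.0208\ldots,$$
with $\mathrm B$ the Beta function. Therefore $h_0\le h$.

For $0\le\rho\le1$ we have $(1-t)/2\le D\le4$. Thus $k_s/k_0$ and $h_s/h_0$ are at most $(2/(1-t))^{s/2}\le1+Cs(1-t)^{-1/8}$. The lower bound for $k_s$ follows from $D\le4$ and $1-\rho^s\le s|\log\rho|$.
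\end{proof}

The following uniform estimates are close to those of \cite{Ts}.

\begin{lem}\label{apriori}
We have $P+\iint k(1-w)+\iint\omega\le C$ and $|\bar u|\le Cs$.
\end{lem}

\begin{proof}
Let $I=\iint k(1-w)$. Notice that $k\ge\frac1{1-t}\ge\frac12$. By (\ref{bath}),
$$\iint\omega\le C(P+I),\qquad\iint h\le\frac34\iint\frac1{1-t}\le CP+\frac34I.$$
Lemma \ref{link} with $\varphi=1$ gives $(1-Cs)I\le\iint(h+Cs\,\omega)$. Hence $I+\iint\omega\le CP$. On the other hand $|\int\nu\,d\mu|=4|\int uy\,dy|\le\frac32$, so $2I\ge P^2-\frac94$. This proves $P\le C$.

For $F=k$ the right side of (\ref{i2}) equals $-2\bar u$. Since $(\nu-\nu')\cdot(x-y)=-p-q$, and since $\sum_iQ(\nu_i,x_i)=0$, we have
$$4\bar uP=\iint k\,(\nu-\nu')\cdot(x-y)=\iint(k-k_s)\,(\nu-\nu')\cdot(x-y).$$
By Cauchy--Schwarz the last term is bounded by $Cs(I\iint\omega)^{1/2}\le CsP$.
\end{proof}

\section{\bf The moments of the normal}

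Define $m\in[0,1]$, a unit vector $e$ and a symmetric trace-free matrix $M$ by
$$\int\nu\,d\mu=4\int uy\,dy=\frac32\,m\,e,\qquad M=\int x\otimes\nu\,d\mu=\int u\,(5\,y\otimes y-\mathrm{Id})\,dy.$$
We write $\nu_e=\nu\cdot e$ and
$$X=\operatorname{tr}M^2,\qquad N=\operatorname{tr}\sqrt{M^2},\qquad z=|Me|.$$
Then
\begin{equation}\label{a12}
a_1=\tfrac{45}{64}m^2,\qquad a_2=\tfrac7{10}X,\qquad X\le\tfrac12N^2,\qquad 2z\le N,
\end{equation}
where the two inequalities use $\operatorname{tr}M=0$.

\begin{lem}\label{zlem}
$z\le1.335-1.25\,m$.
\end{lem}

\begin{proof}
The function $\psi=|y\cdot e|-u\,y\cdot e$ takes values in $[0,2]$ and has integral $\frac38(1-m)$. For a unit vector $\xi$,
$$-\xi\cdot Me=5\int\psi\,\xi\cdot y\,dy+\bar u\,\xi\cdot e\le\frac{10}3\int\psi\,dy+10\int\Big(\xi\cdot y-\frac23\Big)_+dy+Cs.$$
The last integral is $11/1296$, and $110/1296<0.085$.
\end{proof}

\begin{lem}\label{Mlem}
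$z\le0.86$ and $X\le0.29+0.41N$.
\end{lem}

\begin{proof}
If $Y$ is symmetric and trace-free, then $|\operatorname{tr}MY|\le5\int|y\cdot Yy|\,dy$. For
$$Y=\tfrac15(4,-1,-1,-1,-1),\quad(1,-1,0,0,0),\quad(2,-1,-1,0,0),\quad(1,1,-1,-1,0),$$
viewed as diagonal matrices, the right side equals respectively
\begin{equation}\label{facets}
\frac{48}{25\sqrt5}<0.86,\qquad\frac4\pi,\qquad\frac4{\sqrt3},\qquad2.
\end{equation}
The first bound shows that all eigenvalues of $M$ lie in $[-0.86,0.86]$, hence $z\le0.86$.

Let $\lambda_1\ge\lambda_2\ge\dots$ be the positive eigenvalues and $\kappa_1\ge\kappa_2\ge\dots$ the absolute values of the negative ones, both lists being completed by zeros. Each list has sum $N/2$. Changing the sign of $M$ if necessary, we assume $d=\lambda_1-\kappa_1\ge0$. Put $\rho=\lambda_1+\kappa_1\le4/\pi$ and $\gamma=0.41$. From $\sum\lambda_i^2\le\lambda_1^2+\lambda_2(N/2-\lambda_1)$ and the same inequality for the $\kappa_i$ we find
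\begin{equation}\label{theta}
X-\gamma N\le\frac{\rho^2}2-\gamma\rho+d\Big(\frac d2+\kappa_2-\gamma\Big)+(\lambda_2+\kappa_2-2\gamma)\Big(\frac N2-\lambda_1\Big).
\end{equation}
We show that the right side is below $0.289$. Notice that $\rho^2/2-\gamma\rho<0.289$. If $\kappa_2=0$, then $d=0$ and $\lambda_1=N/2$, and we are done. Otherwise $\kappa_2\le\kappa_1$ and $2\lambda_1+\kappa_1+\kappa_2\le4/\sqrt3$ give
$$\frac d2+\kappa_2-\gamma\le\delta(\rho):=\Big(\min\Big\{\frac\rho2,\ \frac4{\sqrt3}-\frac{3\rho}2\Big\}-\gamma\Big)_+.$$
The maximum of $\delta$ is attained at $\rho_1=2/\sqrt3$ and is less than $0.1674$. Also $\delta(4/\pi)=0$.

{\it Case 1:} $\lambda_2+\kappa_2\le2\gamma$. Since $d\le1.72-\rho$, the right side of (\ref{theta}) is at most $\rho^2/2-\gamma\rho+(1.72-\rho)\delta(\rho)$. For $\rho\le\rho_1$ this is at most $1.72\,\delta(\rho_1)<0.289$. On $[\rho_1,4/\pi]$ it is convex, so the same bound holds.

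{\it Case 2:} $\lambda_2+\kappa_2>2\gamma$. Then $\lambda_2>0$, because $\kappa_2\le\rho/2<2\gamma$. So there are two or three eigenvalues of each sign, and exactly two of one sign. It follows that
$$N/2-\lambda_1\le\max\{\lambda_2,\kappa_2\}\le0.86,\qquad\lambda_2+\kappa_2\le\min\{\rho,2-\rho\},$$
where we used the last bound in (\ref{facets}). Moreover $\lambda_1+\lambda_2\le\kappa_1+2\kappa_2$. Hence $d+2\gamma\le3\kappa_2\le\frac32(\rho-d)$, which gives $d\le0.44$. The right side of (\ref{theta}) is therefore at most
$$\rho^2/2-\gamma\rho+0.44\,\delta(\rho)+0.86\,(\min\{\rho,2-\rho\}-2\gamma)_+.$$
This function is convex between consecutive points of the list $0,1,\rho_1,4/\pi$. Its values there are $0$, $0.2844$, $0.2886\ldots$, $0.2885\ldots$
\end{proof}

\section{\bf Cones with large average normal}

The next result is an explicit form of the pinching theorems of \cite{Ts}. The test function is the infinitesimal version of the comparison with translations in \cite{SV, CSV}.

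\begin{prop}\label{large}
If $m\ge3/4$ then $E$ is a half-space.
\end{prop}

\begin{proof}
Write $\nu_e=\nu_e^+-\nu_e^-$. By Lemma \ref{link}, $Q(\nu_e^-,\nu_e^-)=Q(\nu_e^+,\nu_e^-)$, and the stability inequality for $\nu_e^-$ reads
\begin{equation}\label{pm}
\iint k_s\,\nu_e^-(x)\nu_e^+(y)\le\iint h_s\,\nu_e^-(x)\nu_e^-(y).
\end{equation}
Set
$$\ell=\frac65+t,\qquad F=\Big(\frac3{4(1-t)}-\ell\Big)_+,\qquad\tilde k=\ell+F+Cs\,\omega.$$
The tangent line to the convex function $k$ at $t=-0.3$ lies strictly above $\ell$ on $[-1,1]$. Hence $\sup(\ell+F)/k<1$, and Lemma \ref{ker} gives $h_s\le\tilde k\le k_s$. From (\ref{pm}) we obtain
\begin{equation}\label{pm2}
\int\nu_e^-(x)\Big(\int\tilde k\,\nu_e'\,d\mu(y)\Big)d\mu(x)\le0.
\end{equation}

We claim that the inner integral is positive for every $x$. By Lemma \ref{zlem},
$$\int\ell\,\nu_e'\,d\mu(y)=1.8\,m+x\cdot Me\ge1.35-0.3975>0.95.$$
The function $F$ is supported on the two intervals where $|t+0.1|\ge\sqrt{0.46}$, and $tF'\ge0$. Therefore
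$$[4F+tF']=\frac3\pi\int_0^\pi F\sin^2\theta\,d\theta=0.824\ldots$$
On each of these intervals $(1-t^2)^2F=(1+t)^2(1-t)(t^2+0.2t-0.45)$ has one critical point, and the two maxima are below $0.24$ and $0.01$. So (\ref{i2}) gives $|\int Fp\,d\mu(y)|\le0.38$. We split $e$ into its components orthogonal and parallel to $x$, use (\ref{i1}) for the first one, and find
$$\Big|\int F\nu_e'\,d\mu(y)\Big|\le\sqrt{0.83^2+0.38^2}<0.92.$$
In the same way $|\int\omega\,\nu_e'\,d\mu(y)|\le C$, and the claim follows.

Now (\ref{pm2}) shows that $\nu_e\ge0$. The equality $Q(\nu_e,1)=0$ says that $\iint k_s(1-w)\nu_e=0$. Since $\nu_e\not\equiv0$, the normal is constant.
\end{proof}

\section{\bf The energy at short range}

In order to explain the idea, consider a closed hypersurface of $S^4$ and a symmetric matrix $O$. Integrating the divergence of the tangential part of $O\nu$ gives
$$\int\nabla\nu:\big(O-(\nu\cdot O\nu)\mathrm{Id}\big)=3\int x\cdot O\nu.$$
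So the moment $M$, which is a large scale quantity, forces the surface to have curvature. (Related identities for minimal hypersurfaces are used by Perdomo \cite{Pe}.) We prove a two-point version of this fact.

\begin{thm}\label{key}{\bf Short range estimate}

The quantity $\mathcal E=\iint(\frac23r_2+\frac6{25}r_1)(1-w)$ satisfies
$$\mathcal E\ge1.025N-3.05P+4.95(1-\bar u^2)-2.22\,a_1+0.132\,a_2+1.467\,a_3+1.76\,a_4.$$
\end{thm}

The proof involves three functions on $\Gamma$,
$$\alpha=\int r_1w\,d\mu(y),\qquad\beta=\int r_2\big((1-t)w+pq\big)\,d\mu(y),\qquad H=\int r_2\,p\,d\mu(y).$$
Here $w+pq/(1-t)$ is the product of $\nu$ with the image of $\nu'$ under the reflection exchanging $x$ and $y$, as in H\'elein's calibration \cite{H}. By (\ref{i1}) and (\ref{i3}), $\alpha=T_{g_\alpha}$ and $\beta=T_{g_\beta}$, where $g_\alpha=4r_1+tr_1'$ and
$$g_\beta=4r_2-(1-t)r_2'=\frac2{(1-t)^2}-\frac{9.6}{1-t}+7.6+5.28t+2.16t^2.$$

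\begin{lem}\label{three}
At every point of $\Gamma$, and for every $\lambda\in\R$,
$$\alpha\le1.186,\qquad\beta\le1.26,\qquad19\,T_{r_1}+\lambda H\le19\,[r_1]+\frac{45.57}{19}\lambda^2.$$
\end{lem}

\begin{proof}
The polynomials
\begin{align*}
g_\alpha\sin^4\theta&=\tfrac1{25}(1+t)^2t^2(3t+2)(12+14t-21t^2),\\
g_\beta\sin^4\theta&=\tfrac2{25}(1+t)^2t(3t+2)(9t^2-2t-2)
\end{align*}
both have average $1.185$ in $\theta$. The first is negative only on an arc of length less than $0.25$, where it is above $-0.005$. Hence $[g_\alpha]\le1.186$.

The second is negative on two arcs. One has length less than $0.35$, and there it is above $-0.007$. The other is $0<t<(1+\sqrt{19})/9$, where $\sin\theta>0.8$ and the integral in $t$ equals $-0.0917\ldots$ Hence $[g_\beta]\le1.185+\frac2\pi(0.0025+0.115)\le1.26$.

For the last inequality let $S=\sin\theta$. For $a>0$ and real $\eta$, symmetry in $q$ gives
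$$\int_{-S}^S|aq+\eta|\sqrt{S^2-q^2}\,dq=\int_{-S}^S\max\{a|q|,|\eta|\}\sqrt{S^2-q^2}\,dq\le\frac23aS^3+\frac{S\eta^2}a.$$
By (\ref{i2}), $H=-\int uR'S^{-2}\,dy$ with $R=(1+t)^2\Pi$. We take $a=19r_1$, $\eta=-\lambda R'S^{-2}$ and integrate in $t$. The coefficient of $\lambda^2/19$ is
$$\frac3{2\pi}\int_0^\pi\frac{(R')^2}{(1+t)\Pi}\,d\theta=\frac6{25\pi}\int_0^\pi(1+t)(9t^2+10t+2)^2\,d\theta=45.57.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Choose a symmetric orthogonal matrix $O$ with $\operatorname{tr}OM=N$, and set
$$f=x\cdot O\nu,\qquad b=\nu\cdot O\nu,\qquad c=\nu\cdot O\nu',\qquad\delta=\nu-\nu'.$$
Then $\int f\,d\mu=N$ and $f^2+b^2\le1$.

\smallskip
{\it Step 1: the identity.} Let $\Theta=\delta\cdot(wO-c\,\mathrm{Id})(x-y)$. We claim that
\begin{equation}\label{two}
\iint r_2\,\Theta=2\int f\beta\,d\mu.
\end{equation}
Indeed, (\ref{i4}) with $\xi=O\nu-fx$ says that $\int r_2J\,d\mu(y)=0$, where
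$$J(x,y)=w(y\cdot O\nu-ft)-cq+fpq.$$
On the other hand
\begin{align*}
\Theta&=w(f+f'-y\cdot O\nu-x\cdot O\nu')+c(p+q)\\
&=(f+f')\big((1-t)w+pq\big)-J(x,y)-J(y,x),
\end{align*}
and (\ref{two}) follows.

\smallskip
{\it Step 2: two bounds for $\Theta$.} Clearly $\Theta\le(|w|+|c|)\,|\delta|\,|x-y|$. Since $c-b=-\delta\cdot O\nu$ and $c-b'=\delta\cdot O\nu'$, we also have
$$\Theta-bp-b'q=\delta\cdot OV,\qquad V=w(x-y)-p\nu+q\nu'.$$
The difference
$$|x-y|^2-|V|^2=(1-w^2)|x-y|^2-p^2-q^2-2wpq$$
is the Gram determinant of $x-y$, $\nu$, $\nu'$. Hence $|V|\le|x-y|$. We combine the two bounds with weights $\frac35$ and $\frac25$, and obtain
$$\Theta-\tfrac25(bp+b'q)\le2L\sqrt{(1-w)(1-t)},\qquad L=\tfrac25+\tfrac35(|w|+|c|).$$

Let $\Lambda=(1+\frac35|b|)^2\le\frac{64}{25}$. We claim that
$$L^2\le\tfrac12(\Lambda+\Lambda')\,w+\tfrac{64}{25}(1-w).$$
If $w<0$ the right side is at least $\frac{64}{25}\ge L^2$. If $w\ge0$ we use $2c=b+b'-\delta\cdot O\delta$. This gives $w+|c|\le1+\frac12(|b|+|b'|)$, so $L^2\le\frac12(\Lambda+\Lambda')$, and the claim holds again. Consequently
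\begin{align*}
\tfrac14\Theta-\tfrac1{10}(bp+b'q)&\le\tfrac23(1-w)+\tfrac3{32}(1-t)L^2\\
&\le\big(\tfrac23+\tfrac6{25}(1-t)\big)(1-w)+\tfrac3{64}(\Lambda+\Lambda')(1-t)w.
\end{align*}
We multiply by $r_2$, integrate, and use (\ref{two}):
\begin{equation}\label{Elow}
\mathcal E\ge\int\Big(\frac12f\beta-\frac15bH-\frac3{32}\Lambda\alpha\Big)d\mu.
\end{equation}

\smallskip
{\it Step 3: conclusion.} By Lemma \ref{three} and $T_{r_2}\le[r_2]$,
\begin{align*}
\tfrac12f\beta&\ge\tfrac12T_{g_\beta}-0.63(1-f),& -\tfrac15bH&\ge19\,T_{r_1}-1.3775-0.09594\,b^2,\\
-\tfrac3{32}\Lambda\alpha&\ge-0.11119\,\Lambda,& 0&\ge0.65\,T_{r_2}-0.485875.
\end{align*}
From $f^2+b^2\le1$ we have $|b|\le(5-4f)/3$ and $b^2\le1.64-1.6f$. We add the four inequalities, insert these bounds and integrate. The coefficient of $N$ is $1.0254\ldots$ and that of $P$ is $-3.0499\ldots$, so
$$\mathcal E\ge1.025N-3.05P+\int T_g\,d\mu,$$
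where
\begin{align*}
g&=19r_1+0.65r_2+\tfrac12g_\beta\\
&=\frac{1.65}{(1-t)^2}+\frac{12.12}{1-t}-13.77-15.58t-14.646t^2-6.84t^3.
\end{align*}
For this kernel Lemma \ref{spec} gives
$$G_1>2.73,\quad G_2>5.082,\quad G_3>6.417,\quad G_4>6.71,\quad G_l>4.95\ \ (l\ge5).$$
Since $\sum_{l\ge1}a_l=1-\bar u^2$, the theorem follows.
\end{proof}

\section{\bf Cones with small average normal}

In this section we rule out the case $m\le3/4$. Define
$$\Phi=0.703+0.26m^2-2.523m^4+1.025N-(2.378-2.205m^2)X-3.17m^2z^2.$$

\begin{prop}\label{small}
If $m\le3/4$ then $\Phi\le Cs$.
\end{prop}

\begin{proof}
{\it Step 1: the test function.} Let $\sigma=\frac98m\le\frac{27}{32}$ and $\varphi=1-\sigma\nu_e>0$. By Lemma \ref{link}, $Q(\varphi,\varphi)=Q(1,1)=-\iint k_s(1-w)$. With Lemmas \ref{ker} and \ref{apriori}, stability gives
$$\iint k(1-w)\le\iint h\,\varphi\varphi'+Cs.$$
We split the kernels as $k=A+\frac23r_2+\frac{14}5r_1$ and $h=B+\frac34r_1$, where
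$$A=\tfrac43+2t+2.112t^2+1.008t^3,\qquad B=0.716+0.729t+0.63t^2+0.27t^3.$$
By Lemma \ref{three},
$$\iint r_1\varphi\varphi'\le\iint r_1\varphi^2\le1.186\int\varphi^2\,d\mu+(1+\sigma)^2\iint r_1(1-w).$$
Notice that $\frac{14}5-\frac34(1+\sigma)^2\ge\frac6{25}$. Setting $U=\int(1-\nu_e^2)\,d\mu$, we obtain
\begin{equation}\label{s1}
\mathcal E+\iint\big(A(1-w)-B\varphi\varphi'\big)-0.8895\big((1+\sigma^2)P-3\sigma m-\sigma^2U\big)\le Cs.
\end{equation}

\smallskip
{\it Step 2: the polynomial part.} The coefficients of $A=\sum A_lZ_l$ and $B=\sum B_lZ_l$ are
$$\begin{array}{c|llll}
l&0&1&2&3\\\hline
A_l&1.755733\ldots&0.4864&0.120685\ldots&0.0192\\
B_l&0.842&0.168942\ldots&0.036&0.005142\ldots
\end{array}$$
and the double integral in (\ref{s1}) equals
$$\sum_{l=0}^3\Big(A_l\|\mu_l\|^2-B_l\|\mu_l-\sigma(\nu_e\mu)_l\|^2-A_l\|(\nu\mu)_l\|^2\Big).$$
We have $\mu_0=P$, $(\nu\mu)_0=\frac32me$, $\|(\nu\mu)_1\|^2=5X$ and $\|(\nu_e\mu)_1\|^2=5z^2$. From (\ref{i1}), Lemma \ref{spec} and (\ref{a12}),
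$$\|(\nu\mu)_2\|^2=\tfrac9{16}m^2+12a_3,\qquad\|(\nu\mu)_3\|^2=2X+\tfrac{196}{11}a_4.$$
We set aside the term $0.05\|\mu_2\|^2$. Then for $l=1,2,3$ we use
$$a\|v\|^2-a'\|v-v'\|^2\ge-\frac{aa'}{a-a'}\|v'\|^2,\qquad a>a'>0.$$
It follows that the double integral is at least
\begin{multline}\label{s2}
0.9137P^2+2.526\,\sigma mP-3.9504m^2-1.8945\,\sigma^2m^2-2.432X-1.2943\,\sigma^2z^2\\
-(0.1207+0.0734\sigma^2)\big(\tfrac9{16}m^2+12a_3\big)\\
-(0.0192+0.0071\sigma^2)(2X+18a_4)+0.05\|\mu_2\|^2.
\end{multline}
We insert (\ref{s2}) and Theorem \ref{key} in (\ref{s1}), and add (\ref{crof}) multiplied by $5.5m^2$. The resulting coefficients of $a_3$ and $a_4$ are positive, so we drop these terms. Using (\ref{a12}), $\sigma=\frac98m$ and $|\bar u|\le Cs$, we arrive at
\begin{multline}\label{s3}
0.9137P^2-(3.9395-1.317m^2)P+4.95-2.578m^2-2.048m^4+1.025N\\
-(2.378-0.675m^2)X-1.64m^2z^2+\tfrac98m^2U+0.05\|\mu_2\|^2\le Cs.
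\end{multline}

\smallskip
{\it Step 3: elimination of $U$ and $P$.} Let $\pi_e$ be the projection onto $e^\perp$. The matrix $M\pi_eM$ is nonnegative and has trace $X-z^2$. For any unit vector $\xi$,
$$\int(\xi\cdot x)^2\,d\mu\le\frac P5+\sqrt{\frac8{175}}\,\|\mu_2\|.$$
Expanding $\int|\pi_e(\nu-\frac32Mx)|^2\,d\mu\ge0$, we deduce
$$U\ge(X-z^2)\Big(3-0.45P-\frac94\sqrt{\frac8{175}}\,\|\mu_2\|\Big).$$
Let $W=\frac98m^2(X-z^2)\ge0$. The last two terms on the left of (\ref{s3}) add up to at least $3W-0.45WP-1.158W^2$. We now minimize in $P$, and get
\begin{multline*}
0.703+0.26m^2-2.523m^4+1.025N-(2.378-0.675m^2)X\\
-1.64m^2z^2+2.029W-1.214W^2\le Cs.
\end{multline*}
Finally, $a_1+a_2\le1$ gives $W\le\frac{45}{28}m^2(1-\frac{45}{64}m^2)\le0.55$. Hence
$$2.029W-1.214W^2\ge1.36W=1.53m^2(X-z^2),$$
which proves the proposition.
\end{proof}

\begin{lem}\label{num}
If $m\le3/4$ then $\Phi\ge0.02$.
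\end{lem}

\begin{proof}
We regard $m,N,X,z$ as nonnegative variables, subject only to the inequalities in (\ref{a12}) and in Lemmas \ref{zlem} and \ref{Mlem}. From Lemma \ref{zlem} we have $mz\le1.335^2/5$, so
$$3.17m^2z^2\le1.13\,mz\le0.403.$$

{\it Case 1:} $N\ge1.274$. Using $X\le0.29+0.41N$,
$$\Phi\ge0.013+0.899m^2-2.523m^4+(0.05+0.904m^2)N-3.17m^2z^2.$$
If $m\le0.4$, we use $0.899+0.904N-3.17z^2\ge0.1$, which follows from $N\ge2z$ and $z\le0.86$. Then
$$\Phi\ge0.076+0.1m^2-2.523m^4\ge0.027.$$
If $0.4\le m\le0.5$, we use $N\ge2z$ and find
$$\Phi\ge0.013+(0.899m^2-2.523m^4)+(0.1+1.808m^2-1.13m)z\ge0.013+0.067-0.054.$$
If $0.5\le m\le0.75$, then
$$\Phi\ge0.076+(2.05m^2-2.523m^4)-0.403\ge0.076+0.354-0.403.$$

{\it Case 2:} $N\le1.274$. We may take $X=N^2/2$, which in this range is less than $0.29+0.41N$. Then $\Phi$ is concave in $N\in[2z,1.274]$. By Case 1 it suffices to consider $N=2z$, where
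$$\Phi=0.703+0.26m^2-2.523m^4+2.05z-(4.756-1.24m^2)z^2.$$
This is concave in $z$, and $0\le z\le\min\{0.637,\ 1.335-1.25m\}$. At $z=0$ we have $\Phi\ge0.05$, and $z=0.637$ is covered by Case 1. It remains to consider $z=1.335-1.25m$ with $m\ge0.558$. Here the coefficient $4.756-1.24m^2$ can be replaced by $4.37$. The resulting function of $m$ is concave, and it exceeds $0.07$ both at $0.558$ and at $0.75$.
\end{proof}

\section{\bf Dimension reduction}

\begin{proof}[Proof of Theorem \ref{main}]
For $s$ below an absolute constant $s_0$, Proposition \ref{small} and Lemma \ref{num} are incompatible. Hence $m>3/4$, and part a) follows from Proposition \ref{large}.

For part b) we recall three facts from \cite[Sections 9 and 10]{CRS}. First, blow-up limits of a minimizer are minimizing cones, and a point is regular if it has a half-space as a blow-up. (The regularity is $C^\infty$ by \cite{BFV}.) Second, a minimizing cone in $\R^j$ with a singular point other than $0$ produces a singular minimizing cone in $\R^{j-1}$. Third, if the singular sets of all minimizing cones in $\R^j$ are $\mathcal H^d$-null, then those of all minimizers in $\R^{j+i}$ are $\mathcal H^{d+i}$-null.

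Let $j$ be the least dimension in which there is a singular minimizing cone. Such a cone is smooth away from $0$, and therefore stable. Since $j\ge3$ by \cite{SV}, part a) gives $j\ge6$. So minimizers are smooth for $n\le5$, and minimizing cones in $\R^6$ are singular at most at $0$. The third fact, with any $d>0$, gives the bound $n-6$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Figalli and Valdinoci \cite{FV} proved that minimizing graphs over $\R^n$ are affine whenever $\R^n$ contains no singular minimizing cone. This gives a). The main theorem of \cite{CCS2} states that b) holds whenever the stable cones in $\R^j$, $3\le j\le n$, which are smooth away from $0$ are half-spaces. This is Theorem \ref{main} a).
\end{proof}

\end{document}
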